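\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\FS}{\omega_{\mathrm{FS}}}

\begin{document}
\title[Non-pluripolar products of infinite mass]{Non-pluripolar products of infinite mass on compact Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that non-pluripolar products of closed positive $(1,1)$-currents on a compact complex manifold can have infinite mass. This answers a question of Boucksom-Eyssidieux-Guedj-Zeriahi. Examples exist in every dimension at least four, in semi-positive classes, and with currents that are smooth outside a smooth hypersurface. From dimension five on, the manifold can be taken pluriclosed. We also show that Boucksom's singular version of the Demailly-P\u aun bigness criterion fails on a compact complex fourfold.
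\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bedford-Taylor \cite{BT82} defined wedge products of closed positive $(1,1)$-currents with bounded potentials. Boucksom-Eyssidieux-Guedj-Zeriahi \cite{BEGZ10} removed the boundedness assumption on compact K\"ahler manifolds by introducing the non-pluripolar product, and used it to extend Yau's theorem \cite{Yau78} to big classes. Their theory starts from the fact that this product always has finite mass.

On compact Hermitian manifolds, the complex Monge-Amp\`ere equation was solved by Tosatti-Weinkove \cite{TW10}. Degenerate equations were then treated by Nguyen \cite{Ngu16} in semi-positive classes, and by Li-Wang-Zhou \cite{LWZ23} in classes with a bounded potential, with a view to a conjecture of Demailly-P\u aun. As Li-Wang-Zhou point out, their method does not reach general pseudo-effective classes, because the non-pluripolar product is not available there. In this paper we show that, in general, such products do not exist.

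Let $(X,\omega)$ be a compact Hermitian manifold of dimension $n$, and put $d^c=\frac{i}{2\pi}(\bar\partial-\partial)$. Let $T$ be a closed positive $(1,1)$-current, written as $T=dd^cu$ near a compact set $K$. Set
\[
\mathbf M_p(T,K):=\sup_{N>0}\int_{K\cap\{u>-N\}}\big(dd^c\max\{u,-N\}\big)^p\wedge\omega^{n-p}.
\]
Following \cite[Definition 1.1]{BEGZ10}, the non-pluripolar product $\langle T^p\rangle$ is said to be \emph{well defined} on an open set if $\mathbf M_p(T,K)<\infty$ for all such $K$ in that set. This does not depend on $\omega$. It always holds on compact K\"ahler manifolds \cite[Proposition 1.6]{BEGZ10}, and more generally in the Fujiki class. The general case is left open just after that proposition.

\begin{question}[\cite{BEGZ10}]\label{q: begz}
Are non-pluripolar products of closed positive $(1,1)$-currents well defined on every compact complex manifold?
\end{question}

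Our first result gives a negative answer.

\begin{thm}\label{thm: main 1}
For every $n\geq4$ there exist a connected compact Hermitian manifold $(X,\omega)$ of dimension $n$, a smooth hypersurface $D\subset X$, a smooth closed $(1,1)$-form $\beta\geq0$, and closed positive currents $T,T'$ in the Bott-Chern class $\{\beta\}$, with zero Lelong numbers, such that the following hold for all $3\leq p\leq n-1$.
\begin{itemize}
\item[(i)] $T$ is smooth on $X\setminus D$, and $\int_{X\setminus D}T^p\wedge\omega^{n-p}=+\infty$.
\item[(ii)] There is no non-empty open subset of $X$ on which $\langle T'^p\rangle$ is well defined.
\end{itemize}
\end{thm}

\begin{rem}
Boucksom-Guedj-Lu \cite{BGL25} answered Question \ref{q: begz} positively when $X$ has the \emph{bounded mass property}, i.e. when $\int_X(\omega+dd^c\varphi)^n$ is bounded over all smooth $\omega$-psh functions $\varphi$; see also \cite{GL22,LS25}. Xia-Zhang \cite{XZ26} recently proved that this property fails on a Hopf threefold. Their forms are not closed, and Question \ref{q: begz} has a positive answer on their manifold. Indeed, it fibres over $\PP^2$, and the pull-back of a volume form of $\PP^2$ is exact. This forces every closed positive $(1,1)$-current to come from $\PP^2$.
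\end{rem}

The applications to the Demailly-P\u aun conjecture in \cite{Ch16,Ngu16,LWZ23} assume that $X$ has a pluriclosed metric. This assumption does not restore finiteness.

\begin{thm}\label{thm: main 2}
For every $n\geq5$ there exist $(X,\omega)$, $D$, $\beta$, $T$, $T'$ as in Theorem \ref{thm: main 1}, with $dd^c\omega=0$, such that {\rm(i)} and {\rm(ii)} hold for all $3\leq p\leq n-2$.
\end{thm}

\begin{rem}
For classes with a bounded potential $\rho$, the upper bounds on $p$ in both theorems are optimal. If $T=\beta+dd^c\varphi$, Stokes' theorem applied to $\max\{\varphi,\rho-N\}$ bounds the mass of $\langle T^n\rangle$ by $\int_X\beta^n$. If $dd^c\omega=0$, it also bounds the mass of $\langle T^{n-1}\rangle$ by $\int_X\beta^{n-1}\wedge\omega$.
\end{rem}

The currents are convex combinations of smooth semi-positive forms of large mass. Our basic manifolds are flat $\PP^1$-bundles, with an irrational rotation as monodromy, over an Oeljeklaus-Toma threefold or a product of Inoue surfaces. A flat section is then a non-closed hypersurface $Y$, isomorphic to an infinite cyclic covering of the base. We put a smoothed logarithmic pole of weight $1/L$ along a piece of $Y$ of length comparable to $L$. This use of a small pole, flattened slowly at infinity, is modelled on the heat kernel construction of \cite{XZ26}. The new ingredient is a \emph{bounded} psh function on $Y$ whose Levi form has rank two. We take $L$ times this function as the depth of the pole. The resulting mass is of order $L^2\cdot L^{-1}$, and the entire loss of positivity is absorbed by a fixed \emph{closed} form.

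We next turn to top degree and to the following conjecture.

\begin{conjecture}[{\cite[Conjecture 0.8]{DP04}}]\label{conj: dp}
On a compact complex manifold of dimension $n$, a nef class $\{\beta\}$ with $\int_X\beta^n>0$ contains a K\"ahler current.
\end{conjecture}

On K\"ahler manifolds this is a theorem of Demailly-P\u aun, and Boucksom's work on the volume \cite{Bou02} gives the following singular version of it. Suppose that there is $c>0$ such that, for every $\varepsilon>0$, a given class contains a current $T_\varepsilon\geq-\varepsilon\omega$, smooth outside a proper analytic set $Z_\varepsilon$, with $\int_{X\setminus Z_\varepsilon}T_\varepsilon^n\geq c$. Then the class contains a K\"ahler current. Conjecture \ref{conj: dp} asserts that the case $Z_\varepsilon=\emptyset$ of this criterion holds on all compact complex manifolds. We show that the full criterion does not, even for the zero class.

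\begin{thm}\label{thm: main 3}
Let $H=(\C^3\setminus\{0\})/\langle z\mapsto ez\rangle$, let $X=H\times\PP^1$, and let $\omega$ be a Hermitian metric on $X$. Then $X$ carries no K\"ahler current. Nevertheless there is a proper analytic set $Z\subset X$ such that, for every $\varepsilon>0$, some $dd^c$-exact current $T_\varepsilon$, smooth on $X\setminus Z$, satisfies
\[
T_\varepsilon\geq-\varepsilon\omega,\qquad \int_{X\setminus Z}T_\varepsilon^4\geq\frac1\varepsilon .
\]
Moreover, on a modification $\mu:X_\varepsilon\to X$, the current $\mu^*T_\varepsilon$ is the sum of an effective real divisor and a smooth closed form $Q_\varepsilon\geq-\varepsilon\mu^*\omega$ with $\int_{X_\varepsilon}Q_\varepsilon^4\geq1/\varepsilon$.
\end{thm}

\begin{rem}
We do not settle Conjecture \ref{conj: dp}. The modification in Theorem \ref{thm: main 3} depends on $\varepsilon$, and the classes in Theorems \ref{thm: main 1} and \ref{thm: main 2} have $\int_X\beta^n=0$. We also leave open the degrees $p=2$ and $p=n$ in Question \ref{q: begz}.
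\end{rem}

\section{Preliminaries}

We write $\FS=\frac12dd^c\log(1+|w|^2)$ for the Fubini-Study form of $\PP^1$, which has mass one. The letter $C$ denotes positive constants that do not depend on the parameter $L$.

\subsection{A lower bound for non-pluripolar masses}

\begin{lem}\label{lem: lower}
Let $T$ be a closed positive $(1,1)$-current, and let $S$ be a smooth closed $(1,1)$-form with $T\geq S\geq0$. Then $\mathbf M_p(T,K)\geq\int_KS^p\wedge\omega^{n-p}$ for every closed coordinate ball $K$.
\end{lem}

\begin{proof}
Near $K$, write $T=dd^cu$ and $u=s+v$, where $v$ is psh, $s$ is smooth, $dd^cs=S$ and $|s|\leq c$. On the plurifine open set $O_N=\{u>-N\}$ we have $\max\{u,-N\}=s+\max\{v,-N-c\}$. Bedford-Taylor products are local in the plurifine topology \cite{BT87}. Hence
\[
\one_{O_N}(dd^c\max\{u,-N\})^p=\one_{O_N}(S+dd^c\max\{v,-N-c\})^p\geq\one_{O_N}S^p .
\]
The sets $O_N$ increase to a set of full Lebesgue measure, and the lemma follows.
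\end{proof}

\subsection{Admissible pairs}

\begin{defn}
Let $M$ be a connected compact complex manifold with an infinite cyclic covering $\widehat M\to M$, whose deck group is generated by $\gamma$. Let $t\in C^\infty(\widehat M,\R)$. We call $(M,t)$ an \emph{admissible pair of rank $k$} if
\begin{equation}\label{equ: adm}
t\circ\gamma=t+\ell\ \text{ for some }\ell>0,\qquad \eta:=-dd^ct\ \geq\ dt\wedge d^ct,
\end{equation}
and $\eta$ has rank $k$ at every point.
\end{defn}

The form $\eta$ descends to a closed semi-positive form on $M$.

\begin{lem}\label{lem: examples}
\begin{itemize}
\item[(a)] There is an admissible pair of rank $2$ with $\dim M=3$.
\item[(b)] For every $k\geq1$ there is an admissible pair of rank $k$ such that $\dim M=2k$ and $M$ has a pluriclosed metric.
\end{itemize}
\end{lem}

\begin{proof}
Let $\HH$ be the upper half-plane. On $\HH^k\times\C^l$ put $y_i=\operatorname{Im}z_i$ and $t=\frac1k\sum_{i=1}^k\log y_i$. Since $y_i$ is pluriharmonic,
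\[
-dd^ct=\frac1k\sum_{i=1}^kd\log y_i\wedge d^c\log y_i .
\]
This form has rank $k$, and it dominates $dt\wedge d^ct$ by the Cauchy-Schwarz inequality. It remains to choose suitable quotients.

(a) We use an Oeljeklaus-Toma manifold \cite{OT05}. Let $\mathcal O=\Z[b]$ with $b^4=2$, and let $\iota_1,\iota_2,\iota_3$ be the embeddings sending $b$ to $2^{1/4}$, $-2^{1/4}$, $i2^{1/4}$. They realize $\mathcal O$ as a lattice in $\R^2\times\C$, acting on $\HH^2\times\C$ by translations. The map $(\log y_1,\log y_2)$ makes the quotient a bundle of compact tori over $\R^2$.

Since $(b-1)(b+1)(b^2+1)=1$, the elements
\[
a_1=b^2+1,\qquad a_2=(b+1)/(b-1)
\]
are units of $\mathcal O$. We have $\iota_1(a_1)=\iota_2(a_1)=1+\sqrt2$ and $\iota_1(a_2)=\iota_2(a_2)^{-1}>1$. So $a_1,a_2$ act by coordinatewise multiplication on $(\HH^2\times\C)/\mathcal O$, and they induce linearly independent translations of $\R^2$. This action of $\Z^2$ is therefore free, properly discontinuous and cocompact. Let $M$ be the quotient, and let $\widehat M$ be the quotient by $a_2$ alone. The function $t$ is invariant under $a_2$, and $a_1$ increases it by $\log(1+\sqrt2)$.

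(b) Let $\Sigma=(\HH\times\C)/\Gamma$ be an Inoue surface of type $S_M$ \cite{Ino74}. The group $\Gamma$ is generated by a lattice of translations in $\R\times\C$ and by a map $(z,\zeta)\mapsto(\alpha z,\alpha'\zeta)$, where $\alpha>1$ and $\alpha|\alpha'|^2=1$. The metric $y^{-2}\,i\,dz\wedge d\bar z+y\,i\,d\zeta\wedge d\bar\zeta$ is $\Gamma$-invariant and $dd^c$-closed. Hence the product metric on $M=\Sigma^k$ is pluriclosed. Each element of $\Gamma^k$ changes $t$ by an integer multiple of $\ell=\frac1k\log\alpha$. This defines a surjective homomorphism $\Gamma^k\to\Z$, and we let $\widehat M$ be the quotient of $\HH^k\times\C^k$ by its kernel.
\end{proof}

\subsection{A flat $\PP^1$-bundle}\label{sect: bundle}
Let $(M,t)$ be an admissible pair, and let $\lambda=e^{2\pi i\sqrt2}$. Define
\[
G(x,w)=(\gamma x,\lambda w),\qquad X=(\widehat M\times\PP^1)/\langle G\rangle .
\]
Then $X$ is a $\PP^1$-bundle over $M$, and $\FS$ descends to $X$. Fix a Hermitian metric $\omega_M$ on $M$. Omitting pull-backs from the notation, we set
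\[
\beta=\eta+\FS,\qquad\omega=\omega_M+\FS .
\]
The form $\beta$ is closed and semi-positive. The metric $\omega$ is pluriclosed if $\omega_M$ is.

Let $D=\{w=0\}$ and $D_\infty=\{w=\infty\}$. These are smooth hypersurfaces of $X$. Let $Y$ be the image of $\widehat M\times\{1\}$ in $X$. For $s\in\C^*$, the map $m_s(x,w)=(x,w/s)$ induces an automorphism of $X$ over $M$. It preserves the class $\{\beta\}$, because
\[
m_s^*\beta=\beta+\frac12dd^c\log\frac{|s|^2+|w|^2}{1+|w|^2}.
\]

\section{Semi-positive forms of large mass}

In this section we prove the following

\begin{thm}\label{thm: smooth}
Let $(M,t)$ be an admissible pair of rank $k\geq2$. Let $X$ and $\beta$ be as in Section \ref{sect: bundle}, and let $n=\dim X$. There are functions $\varphi_L\in C^\infty(X,\R)$, $L\geq2$, with the following properties.
\begin{itemize}
\item[(a)] $\beta_L:=\beta+dd^c\varphi_L\geq0$, $\|\varphi_L\|_{L^\infty(X)}\leq CL$, and $\varphi_L=0$ on $D_\infty$.
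\item[(b)] If $3\leq p\leq k+1$ and $O\subset X$ is an open set meeting $Y$, then there is $c>0$ such that
\[
\int_O\beta_L^p\wedge\omega_M^{n-p}\geq cL^{p-2}\quad\text{for all large }L .
\]
\end{itemize}
\end{thm}

\begin{rem}
The Chern-Levine-Nirenberg inequality bounds these masses by a power of the sup norm of the potential; compare \cite[Proposition 2.1]{LWZ23}. By Theorem \ref{thm: smooth} and Lemma \ref{lem: examples}(b), growth of arbitrarily high polynomial order does occur, even for closed semi-positive forms on pluriclosed manifolds.
\end{rem}

\subsection{The depth function}
Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and has support in $(-2,2)$. Let $\sigma(t)=e^t/(1+e^t)$ and $\kappa=\sigma\sigma'>0$. On $\widehat M$ define
\[
u=-L\,\chi\Big(\frac tL\Big)\sigma(t)-\chi\Big(\frac t{2L}\Big).
\]
Then $-L-1\leq u\leq0$. Also $u\leq-1$ on $\{|t|\leq2L\}$, and $u$ has support in $\{|t|<4L\}$.

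\begin{lem}\label{lem: depth}
We have
\[
dd^cu\geq\Big(L\kappa(t)\one_{\{|t|\leq L\}}-C\,\one_{\{|t|\leq2L\}}-\frac CL\,\one_{\{|t|\leq4L\}}\Big)\eta .
\]
\end{lem}

\begin{proof}
For a smooth function $F$ of one variable,
\begin{equation}\label{equ: chain}
dd^cF(t)=-F'(t)\,\eta+F''(t)\,dt\wedge d^ct .
\end{equation}
Since $\sigma''=(1-2\sigma)\sigma'$ and $0\leq dt\wedge d^ct\leq\eta$, we get
\[
dd^c(-\sigma(t))=\sigma'\big(\eta-(1-2\sigma)\,dt\wedge d^ct\big)\geq\sigma'\min\{1,2\sigma\}\,\eta\geq\kappa(t)\,\eta .
\]
With $\chi$ and its derivatives evaluated at $t/L$, formula \eqref{equ: chain} gives
\[
dd^c(-L\chi\sigma)=L\chi\,dd^c(-\sigma)+\chi'\sigma\,\eta-\Big(2\chi'\sigma'+\frac{\chi''\sigma}L\Big)dt\wedge d^ct .
\]
The last two terms vanish for $|t|>2L$, and their sum is at least $-C\eta$. Finally, the first two derivatives of $t\mapsto\chi(t/2L)$ are $O(1/L)$, so \eqref{equ: chain} gives $dd^c(-\chi(t/2L))\geq-\frac CL\one_{\{|t|\leq4L\}}\eta$.
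\end{proof}

\subsection{A smoothed pole along $Y$}
On $\widehat M\times\PP^1$ define
\[
\psi=\frac1{2L}\log\frac{|w-1|^2+e^{2Lu}}{|w-1|^2+1},\qquad\theta=\frac{e^{2Lu}}{|w-1|^2+e^{2Lu}} .
\]
Both functions are smooth, including along $w=\infty$, where they vanish. We have $u\leq\psi\leq0$ and $0\leq\theta\leq1$. In particular, $\psi$ has support in $\{|t|<4L\}$.

The form $\omega_1=\frac12dd^c\log(1+|w-1|^2)$ extends smoothly to $\PP^1$, so $\omega_1\leq C\FS$. Define a smooth form $R$ on $\widehat M\times\PP^1$ by
\begin{equation}\label{equ: R}
dd^c\psi=\theta\,dd^cu+R-\frac1L\omega_1 .
\end{equation}

\begin{lem}\label{lem: R}
The form $R$ is semi-positive. For $x\in\widehat M$, let $\Delta_x=\{x\}\times\{|w-1|\leq e^{Lu(x)}\}$. Then $\theta\geq\frac12$ on $\Delta_x$, and $\int_{\Delta_x}R=\frac1{2L}$.
\end{lem}

\begin{proof}
For $w\neq1,\infty$, the function $v=\frac1L\log|w-1|$ is pluriharmonic, and
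\[
\frac1{2L}\log(|w-1|^2+e^{2Lu})=v+F(u-v),\qquad F(s)=\frac1{2L}\log(1+e^{2Ls}).
\]
Here $F'(u-v)=\theta$ and $F''>0$. Hence $R=F''(u-v)\,d(u-v)\wedge d^c(u-v)\geq0$ on this dense open set, and $R\geq0$ everywhere by continuity.

Put $\delta=e^{Lu(x)}$. The restriction of $R$ to $\{x\}\times\C$ is $\frac1{2L}dd^c\log(|w-1|^2+\delta^2)$. This is $\frac1L\FS$ in the coordinate $(w-1)/\delta$, and the unit disc has $\FS$-mass $\frac12$. The bound for $\theta$ is immediate from its definition.
\end{proof}

Put
\[
S=\one_{\{|t|\leq L\}}\big(L\kappa(t)\,\theta\,\eta+R\big)\geq0 .
\]
By \eqref{equ: R} and Lemmas \ref{lem: depth} and \ref{lem: R},
\begin{equation}\label{equ: psi}
dd^c\psi\geq S-C\,\theta\,\one_{\{|t|\leq2L\}}\,\beta-\frac CL\,\one_{\{|t|\leq4L\}}\,\beta .
\end{equation}

\subsection{Summation over the deck group}
About $L$ translates of the support of $\psi$ pass through each point. So the last term of \eqref{equ: psi} stays bounded after summation. The middle term also stays bounded, because the translates of the pole are well separated.

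\begin{lem}\label{lem: sum}
On $\widehat M\times\PP^1$ we have
\[
\sum_{j\in\Z}\one_{\{|t|\leq4L\}}\circ G^j\leq CL,\qquad\sum_{j\in\Z}\big(\theta\one_{\{|t|\leq2L\}}\big)\circ G^j\leq C,\qquad\sum_{j\in\Z}|\psi|\circ G^j\leq CL .
\]
\end{lem}

\begin{proof}
Fix $(x,w)$. Only the indices in $J=\{j:|t(x)+j\ell|\leq4L\}$ contribute to the three sums. Two elements of $J$ differ by at most $8L/\ell$, which gives the first inequality. For the other two we may assume $w\neq\infty$.

Let $q\geq1$ be an integer, and let $q'$ be the integer nearest to $q\sqrt2$. From $|2q^2-q'^2|\geq1$ we get $|q\sqrt2-q'|\geq1/(4q)$, and hence $|\lambda^q-1|\geq1/q$. So the points $\lambda^{-j}$, $j\in J$, are at mutual distance at least $\ell/(8L)$. It follows that
\begin{equation}\label{equ: far}
|\lambda^jw-1|=|w-\lambda^{-j}|\geq\frac{\ell}{16L}
\end{equation}
for all $j\in J$, with at most one exception.

On $\{|t|\leq2L\}$ we have $e^{2Lu}\leq e^{-2L}$. So each index satisfying \eqref{equ: far} contributes at most $CL^2e^{-2L}$ to the second sum. That sum is therefore at most $1+CL^3e^{-2L}\leq C$.

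Each index satisfying \eqref{equ: far} contributes at most $\frac1{2L}\log(1+CL^2)$ to the third sum. The exceptional index contributes at most $\sup|u|\leq L+1$. This gives the third inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: smooth}]
The sum $\Psi=\sum_{j\in\Z}\psi\circ G^j$ is locally finite and $G$-invariant. It defines a smooth function on $X$ that vanishes on $D_\infty$. Sum the translates of \eqref{equ: psi}, and discard all translates of $S$ except $S$ itself. By Lemma \ref{lem: sum} there is a constant $A>0$, independent of $L$, such that
\[
A\beta+dd^c\Psi\geq S\geq0\quad\text{on }\widehat M\times\PP^1 .
\]
Set $\varphi_L=\Psi/A$. Then (a) holds, and $\beta_L\geq S/A$ on the covering.

To prove (b), choose a ball $B\Subset\widehat M$ that injects into $M$, and $\delta>0$, such that $B\times\{|w-1|<\delta\}$ is mapped into $O$. Let $L$ be so large that $|t|\leq L$ on $B$ and $e^{-L}<\delta$. Then $\Delta=\bigcup_{x\in B}\Delta_x$ injects into $O$. On $\Delta$ we have $\theta\geq\frac12$, so
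\[
\beta_L^p\wedge\omega_M^{n-p}\geq A^{-p}S^p\wedge\omega_M^{n-p}\geq A^{-p}\Big(\frac{L\kappa(t)}2\Big)^{p-1}\eta^{p-1}\wedge\omega_M^{n-p}\wedge R .
\]
Since $p-1\leq k$, the form $\eta^{p-1}\wedge\omega_M^{n-p}$ is a positive volume form on $\widehat M$. Thus only the restriction of $R$ to the fibres contributes. Fubini's theorem and Lemma \ref{lem: R} give
\[
\int_O\beta_L^p\wedge\omega_M^{n-p}\geq\frac{L^{p-2}}{(2A)^p}\int_B\kappa(t)^{p-1}\,\eta^{p-1}\wedge\omega_M^{n-p}.
\]
The last integral is positive and independent of $L$.
\end{proof}

\section{Closed positive currents of infinite mass}

\begin{proof}[Proof of Theorems \ref{thm: main 1} and \ref{thm: main 2}]
Take the admissible pair of Lemma \ref{lem: examples}(a) for Theorem \ref{thm: main 1}. For Theorem \ref{thm: main 2}, take the pair of Lemma \ref{lem: examples}(b) with $k=2$, and choose $\omega_M$ pluriclosed. The manifold $X$ of Section \ref{sect: bundle} has dimension $n_0=4$ in the first case and $n_0=5$ in the second. We first treat $n=n_0$, where the only degree to consider is $p=3$. Put $\Omega=\omega_M^{n_0-3}$. This form is invariant under all the maps $m_s$.

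\smallskip
\noindent\textbf{Step 1: convex combinations.}
Given sequences $L_j\geq2$ and $s_j\in\C^*$, set
\[
S_j=m_{s_j}^*\beta_{L_j},\qquad\Theta=\sum_{j\geq1}2^{-j}S_j .
\]
Write $S_j=\beta+dd^cv_j$ with $\sup_Xv_j=0$. Normalized $\beta$-psh functions are bounded in $L^1(X)$. So $v=\sum2^{-j}v_j$ converges in $L^1(X)$, and $\Theta=\beta+dd^cv$ is a closed positive current in $\{\beta\}$.

The masses of the closed positive currents in $\{\beta\}$ are uniformly bounded, and hence so are their Lelong numbers. For each $N$, the current $\Theta$ is the sum of a smooth form and $2^{-N}$ times such a current. Therefore all Lelong numbers of $\Theta$ vanish. We also have
\begin{equation}\label{equ: dom}
\Theta\geq2^{-j}S_j\quad\text{for every }j .
\end{equation}

\smallskip
\noindent\textbf{Step 2: the current $T$.}
By Theorem \ref{thm: smooth}(b), we can choose $L_j$ with $\int_X\beta_{L_j}^3\wedge\Omega\geq j8^j$. Then $\int_XS_j^3\wedge\Omega\geq j8^j$ for any choice of $s_j$.

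The open set $X\setminus D$ is a line bundle over $M$, with fibre coordinate $w'=1/w$ and zero section $D_\infty$. The map $m_s$ multiplies $w'$ by $s$. As $s\to0$, it converges to the projection onto $D_\infty$, with all derivatives, on compact subsets of $X\setminus D$. Since $\beta_L|_{D_\infty}=\eta$, it follows that $m_s^*\beta_L\to\eta$ in $C^\infty_{\rm loc}(X\setminus D)$ for each fixed $L$. Choose $s_j$ so small that
\[
\|S_j-\eta\|_{C^j(\{|w|\geq1/j\})}\leq1,
\]
and let $T=\Theta$. The series defining $T$ converges in $C^\infty_{\rm loc}(X\setminus D)$. By \eqref{equ: dom},
\[
\int_{X\setminus D}T^3\wedge\omega^{n_0-3}\geq8^{-j}\int_XS_j^3\wedge\Omega\geq j\quad\text{for every }j .
\]
This proves (i).

\smallskip
\noindent\textbf{Step 3: the current $T'$.}
Choose a sequence of closed coordinate balls $K_j$ such that every non-empty open set contains a ball occurring infinitely often in the sequence. The interior of $K_j$ contains the image of a point $(x_j,s_j)$ with $s_j\in\C^*$. Then the interior of $m_{s_j}(K_j)$ meets $Y$. By Theorem \ref{thm: smooth}(b), we can choose $L_j$ with
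\[
\int_{K_j}S_j^3\wedge\Omega=\int_{m_{s_j}(K_j)}\beta_{L_j}^3\wedge\Omega\geq j8^j .
\]
Let $T'=\Theta$ for these choices. By \eqref{equ: dom} and Lemma \ref{lem: lower}, $\mathbf M_3(T',K_j)\geq j$. Hence $\mathbf M_3(T',K)=+\infty$ for each ball $K$ that occurs infinitely often. This proves (ii).

\smallskip
\noindent\textbf{Step 4: higher dimensions.}
Let $n>n_0$, and let $\omega'$ be a K\"ahler form on $\PP^{n-n_0}$. Replace $X$ and $D$ by their products with $\PP^{n-n_0}$, and add $\omega'$ to each of $\omega,\beta,T,T'$. A pluriclosed metric remains pluriclosed. For $3\leq p\leq n-n_0+3$ we have
\[
(2^{-j}S_j+\omega')^p\wedge(\omega+\omega')^{n-p}\geq8^{-j}S_j^3\wedge\Omega\wedge\omega'^{\,n-n_0}.
\]
So Steps 2 and 3 give (i) and (ii) for all these $p$. This is the range $p\leq n-1$ when $n_0=4$, and $p\leq n-2$ when $n_0=5$.
\end{proof}

\section{The singular version of the Demailly-P\u aun criterion}

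\subsection{Isolated singularities of large multiplicity}
Let $\omega_H=|z|^{-2}dd^c|z|^2$ on $H$. Let $o=(1,0,0)$, and let $x_0$ be its image in $H$. Xia-Zhang \cite{XZ26} showed that $\omega_H$-psh functions have unbounded Monge-Amp\`ere mass. We need to place a large mass at a single point, with an explicit singularity. The non-closed hypersurface is now $\{z_1=1\}$.

\begin{lem}\label{lem: hopf}
There is $A>0$ with the following property. For every integer $L\geq2$ there is an $A\omega_H$-psh function $\varphi$ on $H$, continuous on $H\setminus\{x_0\}$, such that near $o$
\begin{equation}\label{equ: sing}
\varphi=\frac1L\log\max\big\{|z_1-1|,\ c_L|z-o|^m\big\}+(\text{a continuous function}),
\end{equation}
where $m=L^2+2$ and $c_L>0$.
\end{lem}

\begin{proof}
Let $r=\log|z-o|$. On $\{r\geq0\}$ we have $|z|\leq2|z-o|$, and hence
\begin{equation}\label{equ: r}
0\leq dd^cr\leq C\omega_H,\qquad dr\wedge d^cr\leq C\omega_H .
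\end{equation}
Let $W\in C^1(\R)$ be determined by
\[
W(r)=2r-2L-2\ \text{ for }r\geq L,\qquad W''=-L\ \text{ on }(0,L),\qquad W''=0\ \text{ on }(-\infty,0).
\]
Then $W$ is increasing, $W\leq-2$ on $(-\infty,L]$, and $W(r)=mr+W(0)$ for $r\leq0$. Put
\[
V=\max\{\log|z_1-1|,\ W(r)\}.
\]
By \eqref{equ: r}, the function $W(r)$ is $CL\omega_H$-psh on $\C^3\setminus\{0\}$, and so is $V$. On the open set $\{|z_1-1|>e^{-2}\}$ we have $V=\max\{\log|z_1-1|,\,2r-2L-2\}$, which is psh. Since $e^{-2}<\frac14$, we conclude that
\begin{equation}\label{equ: V}
dd^cV\geq-CL\,\one_U\,\omega_H,\qquad U=\{|z_1-1|<\tfrac14\}.
\end{equation}
Moreover, $V=\log|z_1-1|$ for $|z|\leq\frac12$, and $V=2r-2L-2$ for $r\geq2L+2$.

Fix a smooth function $\chi_1(z)$ that equals $1$ for $|z|\leq\frac14$ and $0$ for $|z|\geq\frac12$. Fix a smooth function $\chi_2(r)$ that equals $0$ for $r\leq1$ and $1$ for $r\geq2$. Set
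\[
q=\chi_1\log|z_1-1|+\chi_2(r)(2r-2L-2),\qquad\psi=\frac{V-q}L .
\]
The function $q$ is smooth. Let $K=\{\frac14\leq|z|\leq9\}$ and $K_L=\{\frac14\leq|z|\leq e^{2L+3}\}$. We have $dd^cq=0$ for $|z|<\frac14$, $dd^cq\leq CL\omega_H$ on $K$, and $dd^cq=2dd^cr\leq C\omega_H$ for $|z|>9$. The function $\psi$ vanishes for $|z|\leq\frac14$ and for $|z|\geq1+e^{2L+2}$. Together with \eqref{equ: V}, this gives
\[
dd^c\psi\geq-C\Big(\one_U+\one_K+\frac1L\one_{K_L}\Big)\omega_H .
\]
An orbit of $z\mapsto ez$ meets $U$ at most once, $K$ at most four times, and $K_L$ at most $2L+5$ times. Hence the locally finite sum $\varphi(z)=\sum_{j\in\Z}\psi(e^jz)$ is $A\omega_H$-psh, with $A$ independent of $L$. Since $\psi$ is continuous away from $o$, the function $\varphi$ is continuous on $H\setminus\{x_0\}$, and \eqref{equ: sing} holds with $c_L=e^{W(0)}$.
\end{proof}

\subsection{Almost nef classes on modifications}

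\begin{lem}\label{lem: P}
For every integer $L\geq2$ there are a modification $\mu:H'\to H$, which is an isomorphism over $H\setminus\{x_0\}$, a smooth closed real $(1,1)$-form $P$ on $H'$, and an effective real divisor $N$ lying over $x_0$, such that $P+[N]$ is $dd^c$-exact and
\[
P\geq-(A+1)\mu^*\omega_H,\qquad\int_{H'}P^3\leq-L .
\]
\end{lem}

\begin{proof}
Let $\varphi$ and $m$ be as in Lemma \ref{lem: hopf}. Let $I\subset\mathcal O_H$ be the ideal, cosupported at $x_0$, generated by $z_1-1$ and the monomials of degree $m$ in $z-o$. It has the same integral closure as $(z_1-1,z_2^m,z_3^m)$, so its multiplicity is $m^2$. By Hironaka's theorem there is a composition $\mu:H'\to H$ of blow-ups with smooth centres over $x_0$ such that $I\cdot\mathcal O_{H'}=\mathcal O(-E)$ for an effective divisor $E$. Then $(-E)^3=-m^2$.

Choose a smooth metric on $\mathcal O(E)$, with canonical section $s_E$ and curvature form $\Theta_E$. Thus $dd^c\log|s_E|=[E]-\Theta_E$. The pulled-back generators of $I$, divided by a local equation of $E$, are holomorphic and have no common zero. By \eqref{equ: sing}, the function
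\[
f=\varphi\circ\mu-\frac1L\log|s_E|
\]
therefore extends continuously to $H'$. It satisfies
\[
A\mu^*\omega_H-\frac1L\Theta_E+dd^cf\geq0
\]
outside $E$, and hence on $H'$, because $f$ is continuous.

Since $\mu$ is a composition of blow-ups with smooth centres, there is an effective real divisor $F$ over $x_0$, with a smooth curvature form $\Theta_F$, such that $\omega'=\mu^*\omega_H-\Theta_F>0$. We now use Richberg's theorem \cite{Ric68}; see also \cite[Chapter I, \S5.E]{Dem}. It says that if $\alpha$ is a smooth real $(1,1)$-form, $f$ is continuous, and $\alpha+dd^cf\geq0$, then for every $\tau>0$ there is a smooth function $f_\tau$ with $\alpha+\tau\omega'+dd^cf_\tau\geq0$. For $0<\tau\leq1$ we obtain
\[
P_\tau:=-\frac1L\Theta_E-\tau\Theta_F+dd^cf_\tau\geq-(A+1)\mu^*\omega_H .
\]
As $\tau\to0$, the integral $\int_{H'}P_\tau^3=(-E/L-\tau F)^3$ tends to $-m^2/L^3<-L$. Take $P=P_\tau$ and $N=E/L+\tau F$ with $\tau$ small.
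\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main 3}]
A compact complex manifold with a K\"ahler current is in the Fujiki class \cite[Theorem 3.4]{DP04}, so its first Betti number is even. Since $b_1(X)=1$, there is no K\"ahler current on $X$.

All Hermitian metrics on $X$ are comparable, so we may assume $\omega=\omega_H+\FS$. Take $\mu,P,N$ from Lemma \ref{lem: P}, and write $\mu$ also for the induced map $X_\varepsilon=H'\times\PP^1\to X$. Define
\[
Q_\varepsilon=\varepsilon\Big(\frac P{A+1}-\FS\Big),\qquad N_\varepsilon=\varepsilon\Big(\frac{N\times\PP^1}{A+1}+H'\times\{0\}\Big).
\]
Then $Q_\varepsilon\geq-\varepsilon\mu^*\omega$, and
\[
\int_{X_\varepsilon}Q_\varepsilon^4=-\frac{4\varepsilon^4}{(A+1)^3}\int_{H'}P^3\geq\frac{4\varepsilon^4L}{(A+1)^3}.
\]
The constant $A$ does not depend on $L$, so we can choose $L$ to make the right-hand side at least $1/\varepsilon$.

We have $Q_\varepsilon+[N_\varepsilon]=dd^c\Phi$ for an $\varepsilon\mu^*\omega$-psh function $\Phi$. This function is bounded above, so it descends to an $\varepsilon\omega$-psh function on $X$. Let $T_\varepsilon$ be the $dd^c$ of that function. Then $\mu^*T_\varepsilon=Q_\varepsilon+[N_\varepsilon]$. Outside
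\[
Z=(\{x_0\}\times\PP^1)\cup(H\times\{0\}),
\]
the current $T_\varepsilon$ is smooth and is identified with $Q_\varepsilon$ by $\mu$. Hence $\int_{X\setminus Z}T_\varepsilon^4=\int_{X_\varepsilon}Q_\varepsilon^4\geq1/\varepsilon$, as required.
\end{proof}

\end{document}
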